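# Even Orthogonal Motives, Eigenvarieties and Potential Automorphy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a potential automorphy theorem for representations of the Galois group of a totally real field into $\mathrm O_{2n}$ whose Hodge–Tate cocharacters are regular for $\mathrm{SO}_{2n}$. The weight $0$ may occur twice, and no ordinarity is assumed. The proof compares the eigenvarieties of a definite unitary group and a definite orthogonal group.

We deduce the meromorphic continuation and functional equation of the $L$-function for motives over $\mathbb Q$ with full even orthogonal monodromy, middle Hodge number $2$, all other Hodge numbers at most $1$, and complex conjugation of trace zero. Weighted Dwork families provide such motives in every even rank $\geq 4$.

## 1. Introduction

Let $F$ be a totally real field, let $n\geq 2$, and consider an irreducible geometric representation
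$$\rho : G_F\to \mathrm O_{2n}(\overline{\mathbb Q}_p).$$
One expects $\rho$ to come from an automorphic form on an even orthogonal group, in the discrete series at infinity, precisely when it has the following two properties.

- **(R)** Regular weights: For each $\tau:F\to\overline{\mathbb Q}_p$, the $\tau$-Hodge–Tate weights are $\pm k_{\tau,1},\dots,\pm k_{\tau,n}$ with $k_{\tau,1}>\dots>k_{\tau,n}\geq 0$.
- **(O)** Oddness: Every complex conjugation has trace $0$.

If all $k_{\tau,n}$ are positive, the weights are distinct, and the potential automorphy theorems of Barnet-Lamb–Gee–Geraghty–Taylor [BLGGT] are available. If some $k_{\tau,n}$ vanishes, the weight $0$ is repeated and those theorems do not apply. This excludes $(n-1,\dots,1,0)$, which corresponds to trivial coefficients. It is also the only choice without gaps, and so by Griffiths transversality it is the one that occurs in families with big monodromy. In this paper we treat the repeated weight.

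### 1.1. Galois Representations

**1.1.1.** Fix $\overline{\mathbb Q}_p\cong\mathbb C$. For an integer $h\geq0$, let $I(h)$ be the representation of $W_{\mathbb R}$ induced from $(z/\bar z)^h$, so that $I(0)=1\oplus\mathrm{sgn}$. For a finite totally real extension $K/F$, we call $\rho|_{G_K}$ *automorphic* if there is a cuspidal representation $\Pi$ of $\mathrm{GL}_{2n}(\mathbb A_K)$ with
$$\mathrm{rec}(\Pi_v)^{ss}\cong WD(\rho|_{G_{K_v}})^{ss},\qquad \mathrm{rec}(\Pi_\tau)\cong\bigoplus_j I(k_{\tau,j})$$
at all finite places $v$ and all real places $\tau$. Here $ss$ also forgets the monodromy operator. For distinct weights this agrees with the notion in [BLGGT], by local-global compatibility and Clozel's purity lemma. We put
$$\Lambda(s,\rho)=\prod_{\tau,j}\Gamma_{\mathbb C}(s+k_{\tau,j})\prod_{v\nmid\infty}L(s,WD(\rho|_{G_{F_v}}))$$
and write $\epsilon(s,\rho)$ for the corresponding product of local $\epsilon$-factors.

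**1.1.2. Theorem** (proved in §3.1). *Suppose we are given*

- *a prime $p>4n+2$ which splits completely in $F$,*
- *a continuous, finitely ramified $\rho:G_F\to\mathrm O_{2n}(\overline{\mathbb Q}_p)$ satisfying (R) and (O),*
- *a finite extension $F^{avoid}/F$,*

*such that $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible and, for each $v\mid p$,*

- *$\rho|_{G_{F_v}}$ is crystalline and potentially diagonalizable,*
- **(G)** *the eigenvalues of crystalline Frobenius are $\varphi_{v,1}^{\pm1},\dots,\varphi_{v,n}^{\pm1}$, and $p^b\prod_j\varphi_{v,j}^{a_j}$ is not a root of unity for any $b\in\mathbb Z$ and any non-zero $a\in\{-2,\dots,2\}^n$.*

*Then there is a finite totally real Galois extension $F'/F$, linearly disjoint from $F^{avoid}$, such that $\rho|_{G_K}$ is automorphic whenever $F\subset K\subset F'$ and $F'/K$ is soluble. Moreover, $\Lambda(s,\rho)$ is meromorphic on $\mathbb C$ and $\Lambda(s,\rho)=\epsilon(s,\rho)\Lambda(1-s,\rho)$.*

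Potential diagonalizability is automatic if $2k_{\tau,1}\leq p-2$ for all $\tau$ [BLGGT, Lemma 1.4.3].

**1.1.3.** Potential automorphy in arbitrary rank began with Harris–Shepherd-Barron–Taylor [HSBT]. That paper and its successors, including [BLGGT], [PT] and [Q], require distinct weights in the standard representation. Repeated weights are treated in rank four, under an ordinarity hypothesis, by Boxer–Calegari–Gee–Pilloni [BCGP1].

For even orthogonal groups, Peng–Whitmore [PW] prove an $R=\mathbb T$ theorem for rigid residual representations. The difference between the two notions of regularity also arises in the construction of Galois representations by Kret–Shin [KS]. Fakhruddin–Khare–Patrikis [FKP, §1] ask for potential automorphy methods intrinsic to the group. Our regularity and oddness hypotheses are the intrinsic ones, although we still require irreducibility in $\mathrm{GL}_{2n}$.

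**1.1.4.** The proof has three steps.

1. We show that, after base change, $\rho$ gives a non-classical point of a unitary eigenvariety. We reach it from an ordinary point by passing through a companion point of a diagonal representation. This uses results of Breuil–Hellmann–Schraen [BHS1], [BHS2] and Wu [Wu]. Related ways of moving along the trianguline variety appear in [HMS] and [NT].
2. A dimension count in the style of Khare–Wintenberger shows that $\rho$ is a limit of potentially automorphic orthogonal representations with distinct weights. An ordinary version of this idea is used for $\mathrm{GSp}_4$ in [BCGP2].
3. We take the limit on the eigenvariety of a definite orthogonal group (compare [Ta1]). There the limiting weight is dominant, and we adapt Chenevier's classicality argument for non-critical points [Ch2, Prop. 4.2].

The last step uses Arthur's classification [Ar], [Ta2]. The inputs left open in [Ar] are supplied by the preprints [AGIKMS] and [HD].

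### 1.2. Motives

**1.2.1.** By an *orthogonal compatible system* we mean a family of continuous semisimple representations $\rho_\ell$ of $G_F$ on quadratic spaces of dimension $2n$ over $\mathbb Q_\ell$, with Hodge–Tate weights independent of $\ell$, and with the following property. For almost all $v$ there is a polynomial $P_v\in\mathbb Q[X]$, whose roots have absolute value $1$, such that for every $\ell$:

- $\rho_\ell$ is unramified at $v$ if $v\nmid\ell$, and crystalline at $v$ if $v\mid\ell$;
- the corresponding Frobenius has characteristic polynomial $P_v$.

Non-degenerate pieces of $H^{2m}(X)(m)$ cut out by algebraic correspondences give such systems, by theorems of Deligne, Faltings and Katz–Messing.

**1.2.2. Theorem** (proved in §3.2). *Let $(\rho_\ell)$ be an orthogonal compatible system satisfying (R) and (O). Suppose that the Zariski closure of $\rho_\ell(G_F)$ contains $\mathrm{SO}_{2n}$ for a set of primes $\ell$ of density one. If $F=\mathbb Q$, it suffices to assume this for a single $\ell$. Then Theorem 1.1.2 applies to $\rho_p$ for a set of primes $p$ of positive density.*

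**1.2.3.** Put $d=2n+1$ and consider the hypersurfaces
$$X_t:\ x_1^d+\dots+x_{2n-1}^d+2x_{2n}^d=d\,t\,x_1\cdots x_{2n-1}x_{2n}^2$$
in $\mathbb P^{2n-1}$. The group $H=\{\zeta\in\mu_d^{2n}:\zeta_1\cdots\zeta_{2n-1}\zeta_{2n}^2=1\}$ acts on them. The motive $M_t=H^{2n-2}_{prim}(X_t)^H(n-1)$ has rank $2n$ and Hodge numbers $(1,\dots,1,2,1,\dots,1)$.

**1.2.4. Theorem** (proved in §3.3). *Let $n\geq2$. For all but finitely many rational numbers $t<1$, the motive $M_t$ becomes automorphic over a totally real field, and its $L$-function has a meromorphic continuation and a functional equation.*

For $t>1$ property (O) fails, and we prove nothing about those fibres.

## 2. The Eigenvarieties

In this section $F,p,\rho$ are as in Theorem 1.1.2, and $N=2n$. We work over a finite extension $E/\mathbb Q_p$ which we enlarge when necessary. Irreducible components are understood geometrically.

The cyclotomic character $\varepsilon$ has Hodge–Tate weight $1$. For a $p$-adic field $M$ we write $z^k=\prod_\tau\tau(z)^{k_\tau}$, and $\mathrm{unr}(a)$ is the unramified character of $M^\times$ sending uniformizers to $a$. Let $\mathcal R(\delta)$ be the rank one $(\varphi,\Gamma)$-module attached to a character $\delta$. Then $\mathcal R(z^k\mathrm{unr}(a))$ is crystalline with weights $k$ and linearised Frobenius $a$. A non-zero map $\mathcal R(\delta)\to\mathcal R(\delta')$ exists if and only if $\delta=z^a\delta'$ with all $a_\tau\geq0$ [KPX, §6.2].

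### 2.1. Statements

We first choose a triangulation and state the two main propositions. The rest of §2 contains their proofs.

**2.1.1. Lemma.** *Let $v\mid p$. After permuting and inverting the $\varphi_{v,j}$, the representation $\rho|_{G_{F_v}}$ has a self-dual triangulation with parameter*
$$(\delta_{v,1},\dots,\delta_{v,n},\delta_{v,n}^{-1},\dots,\delta_{v,1}^{-1}),\qquad \delta_{v,j}=z^{k_{v,j}}\mathrm{unr}(\varphi_{v,j}).$$

*Proof.* Refine the Hodge filtration of $D_{cris}$ to a full self-dual flag $\mathcal H_\bullet$. We need a $\varphi$-stable self-dual flag opposite to it. By (G), Frobenius is diagonalizable and its eigenlines are isotropic. Choose an eigenline $\mathcal L\not\subset\mathcal H_1^\perp$. Then $\mathcal L^\perp/\mathcal L\cong\mathcal H_1^\perp/\mathcal H_1$, and we continue by induction. ∎

**2.1.2. Definition.** A *regular approximation* of $\rho$ is a sequence of representations $\rho_m:G_F\to\mathrm O_N(\mathcal O_E)$, unramified outside a fixed finite set and converging uniformly to $\rho$, such that for $v\mid p$:

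- $\rho_m|_{G_{F_v}}$ is crystalline with weights $\pm k^{(m)}_{v,j}$ and Frobenius eigenvalues $(\varphi^{(m)}_{v,j})^{\pm1}$;
- the characters $\delta^{(m)}_{v,j}=z^{k^{(m)}_{v,j}}\mathrm{unr}(\varphi^{(m)}_{v,j})$ converge to $\delta_{v,j}$;
- the integers $k^{(m)}_{v,j}-k^{(m)}_{v,j+1}$ and $k^{(m)}_{v,n}$ tend to $+\infty$.

**2.1.3. Proposition.** *There are a regular approximation $(\rho_m)$ and a finite totally real Galois extension $F'/F$, linearly disjoint from $F^{avoid}\overline F^{\ker\bar\rho}$, such that every $\rho_m|_{G_{F'}}$ is automorphic.*

**2.1.4. Proposition.** *Let $K/F$ be a finite totally real extension such that $[K:\mathbb Q]$ is even and $\bar\rho|_{G_K}$ is irreducible. If $(\rho_m)$ is a regular approximation and every $\rho_m|_{G_K}$ is automorphic, then $\rho|_{G_K}$ is automorphic.*

### 2.2. The Trianguline Variety

**2.2.1.** Let $M$ be a $p$-adic field with residue field $\mathbb F_q$, and let $\bar r$ be an $N$-dimensional residual representation of $G_M$. Let $U_{tri}(\bar r)$ be the set of pairs $(r,\delta)$ where $r$ is a lift of $\bar r$ which is trianguline with regular parameter $\delta$ [BHS1, §2.2]. Let $X_{tri}(\bar r)$ be its Zariski closure in the rigid space of all pairs of a lift and a character of $(M^\times)^N$.

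Regularity of $\delta$ is a Zariski open condition. It holds if $\delta=z^k\mathrm{unr}(\varphi)$ with $\varphi_i/\varphi_j\notin\{1,q\}$ for $i\neq j$. We call such a $\delta$ *generic*. We use two facts.

- **(T1)** $U_{tri}(\bar r)$ is smooth and Zariski open in $X_{tri}(\bar r)$. A trianguline deformation of one of its points to an Artin local $E$-algebra $A$ defines an $A$-point of it [BHS1, Thm 2.6 and its proof].
- **(T2)** A point of $X_{tri}(\bar r)$ with generic parameter lies on a unique irreducible component. The weights need not be distinct [Wu, Thm 1.4].

Suppose $r$ is crystalline with weights $k_{\tau,1}\geq\dots\geq k_{\tau,N}$. For any ordering $\varphi$ of its Frobenius eigenvalues we call $(r,z^k\mathrm{unr}(\varphi))$ a *dominant point*. It is *non-critical* if $r$ is trianguline with this parameter. As in [BLGGT, §1.4], we write $r\sim r'$ if $r$ and $r'$ lie on a common component of a crystalline lifting space.

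The following lemma extends a construction in [BHS2, §2.2] to repeated weights.

**2.2.2. Lemma.** *Let $(r,\delta)$ be a generic non-critical dominant point and let $r\sim r'$. Then some dominant point $(r',\delta')$ lies on the component of $X_{tri}(\bar r)$ through $(r,\delta)$.*

*Proof.* Let $Z$ be the crystalline component containing $r$ and $r'$. Orderings of the Frobenius eigenvalues form a finite flat cover of $Z$. Let $\widetilde Z$ be a component of this cover through $(r,\delta)$. It surjects onto $Z$.

Over $\widetilde Z$ the modules $D_{cris}$ form a filtered vector bundle. The locus where the parameter is generic and the flag of eigenlines is in general position with the Hodge filtrations is Zariski open. It is non-empty, hence dense, and it maps into $U_{tri}(\bar r)$. So the irreducible space $\widetilde Z$ maps into one component of $X_{tri}(\bar r)$. ∎

### 2.3. The Unitary Eigenvariety

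**2.3.1.** Enlarge $F^{avoid}$ so that it is Galois over $F$ and contains $\overline F^{\ker\bar\rho}(\zeta_p)$. Let $S$ be a finite set of finite places containing those above $p$, those where $\rho$ ramifies, and at least one other.

Choose a CM quadratic extension $F_1/F$ which is split at $S$ and not contained in $F^{avoid}$. Choose a character $\psi$ of $G_{F_1}$, crystalline above $p$, with $\psi\psi^c=\varepsilon^{1-N}$ [BLGGT, Lemma A.2.5]. The symmetric pairings $(x,\rho(c)y)$, for complex conjugations $c$, make $\rho\otimes\psi$ polarized and totally odd.

We apply [BLGGT, Prop. 3.3.1] and then make a soluble base change with prescribed completions. This gives a CM field $L\supset F_1$, Galois over $F$ and linearly disjoint from $F^{avoid}$, with the following properties. Here $r=(\rho\otimes\psi)|_{G_L}$.

- $\bar r$ is ordinarily automorphic.
- $L/L^+$ is unramified at all finite places, $[L^+:\mathbb Q]$ is even, and $\psi|_{G_L}$ is unramified away from $p$.
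- For $w\mid p$, the representation $\bar r_w$ is trivial and $r_w\sim\bigoplus_i\chi_i$ for some crystalline characters $\chi_i$.

We have $\zeta_p\notin L$, and $\bar r(G_{L(\zeta_p)})$ is adequate because $p>2N+2$.

**2.3.2.** Choose one place $w$ of $L$ over each place of $L^+$ above $S$. Put $X=\prod_{w\mid p}X_{tri}(\bar r_w)$, and let $\mathfrak X^p$ be the product of the generic fibres of the lifting rings at the remaining $w$.

Consider the definite unitary group of rank $N$ for $L/L^+$ which is quasi-split at all finite places. For a sufficiently small tame level $U^p$, hyperspecial outside $S$, let $\mathcal E_U$ be the $\bar r$-part of its eigenvariety. Its points are pairs $(r',\delta')$ with $r'$ a polarized deformation of $\bar r$ unramified outside $S$. We normalise $\delta'$ as on the trianguline variety.

- **(U1)** Only finitely many points of $\mathcal E_U$ have a given restriction of $\delta'$ to the units and given absolute values $|\delta'_i(p)|$. A point with $\delta'=z^k\mathrm{unr}(\varphi)$ is classical if all $k_{\tau,i}-k_{\tau,i+1}$ are large enough in terms of these absolute values [Em1, §§4.2, 4.4].

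Patching gives an open polydisc $\mathbb U$ and a closed subspace $X_p\subset X\times\mathfrak X^p\times\mathbb U$ with the following properties. Our hypotheses are those of [Wu, Thm 1.1].

- **(U2)** $X_p$ is a union of irreducible components [BHS1, §3].
- **(U3)** Each polarized deformation $r'$ unramified outside $S$ determines local lifts $r'_p$, $r'^{\,p}$ and a point $u\in\mathbb U$. We have $(r',\delta')\in\mathcal E_U$ if and only if $((r'_p,\delta'),r'^{\,p},u)\in X_p$ [BHS1, §§3–4].
- **(U4)** If a point of $X_p$ has parameter $z^k\mathrm{unr}(\varphi)$, then it remains in $X_p$ when each $k_\tau$ is rearranged into decreasing order and $\varphi$ is left unchanged. This is a case of the strong linkage theorem [BHS2, Thm 5.5].

Conjugation by matrices congruent to $1$ preserves all irreducible components, so the choice of framing will not matter.

Restricting the triangulations of Lemma 2.1.1 to $L$ and twisting by $\psi$ gives a non-critical dominant point $x_0\in X$. It is generic by (G). Let $X_0$ be the component through it.

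**2.3.3. Proposition.** *If $U^p$ is small enough, then $X_0\times\mathfrak X^p\times\mathbb U\subset X_p$.*

*Proof.* We make the following constructions at each $w\mid p$ and omit $w$ from the notation.

Twisting the $\chi_i$ by unramified characters close to $1$, we may assume that their Frobenius eigenvalues are generic. By Lemma 2.2.2, the component $X_0$ contains a dominant point
$$x_1=\Big(\bigoplus_i\chi_i,\ z^k\mathrm{unr}(\varphi')\Big).$$
Number the $\chi_i$ so that $\chi_i$ has Frobenius eigenvalue $\varphi'_i$. For a large multiple $a$ of $p-1$ put $\chi_i'=\chi_i\varepsilon^{a(N-i)}$, and define
$$x_2=\Big(\bigoplus_i\chi_i,\ (\chi_i)_i\Big),\qquad x_3=\Big(\bigoplus_i\chi'_i,\ (\chi'_i)_i\Big).$$
The point $x_1$ is obtained from $x_2$ by sorting the weights. The point $x_3$ is generic, dominant and non-critical, and $\bigoplus\chi_i'$ is ordinary with distinct weights.

Both $x_2$ and $x_3$ belong to the family of diagonal points obtained by twisting the $\chi_i$ by characters of the cyclotomic $\mathbb Z_p$-extension. This family is a polydisc, and a dense subset of it lies in $U_{tri}$. Hence $x_2$ and $x_3$ lie on the same component $X_1$ of $X$.

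Let $C$ be a component of $\mathfrak X^p$. By [BLGGT, Thm 4.4.1] there is a regular algebraic, conjugate self-dual cuspidal representation $\pi$, unramified outside $S$, whose Galois representation $r(\pi)$ lifts $\bar r$ and satisfies
$$r(\pi)^p\in C,\qquad r(\pi)_w\sim\bigoplus_i\chi'_i\quad(w\mid p).$$
Since the local components of $\pi$ are generic, $C$ is the only component containing $r(\pi)^p$ [BLGGT, Lemma 1.3.2]. There are finitely many $C$, so we can choose $U^p$ such that all these $\pi$ descend to level $U^p$.

By Lemma 2.2.2, some dominant point $x_4$ over $r(\pi)_p$ lies on $X_1$. Ordinarity is preserved by $\sim$ [BLGGT, §1.4]. The Frobenius eigenvalues of $r(\pi)_w$ therefore have widely separated valuations, so $x_4$ is generic.

The representation $\pi_w$ is an irreducible unramified principal series, so every ordering of these eigenvalues gives a point of $\mathcal E_U$. By (U3), the space $X_p$ contains a point $(x_4,r(\pi)^p,u)$. By (U2) and (T2), it contains $X_1\times C\times\mathbb U$.

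In particular $(x_2,r(\pi)^p,u)\in X_p$. By (U4) we get $(x_1,r(\pi)^p,u)\in X_p$. A second application of (U2) and (T2) gives $X_0\times C\times\mathbb U\subset X_p$. ∎

### 2.4. The Orthogonal Family

**2.4.1.** Let $\mathfrak X$ be the generic fibre of the deformation ring of $\bar\rho$ as an $\mathrm O_N$-valued representation of $G_{F,S}$. Fix a representative of the universal deformation. Let $Y$ be the closed subspace of tuples $y=(\rho_y,(\delta_{y,v,j})_{v\mid p,\,j\leq n})$ with $\rho_y\in\mathfrak X$ and
$$\big(\rho_y|_{G_{F_v}},(\delta_{y,v,1},\dots,\delta_{y,v,n},\delta_{y,v,n}^{-1},\dots,\delta_{y,v,1}^{-1})\big)\in X_{tri}(\bar\rho|_{G_{F_v}})\quad\text{for all }v\mid p.$$
Lemma 2.1.1 gives a point $y_0\in Y$. Restriction of characters to $\mathbb Z_p^\times$ defines a map $\kappa:Y\to\mathcal W$, where $\mathcal W$ is smooth of dimension $n[F:\mathbb Q]$.

**2.4.2. Lemma.** *We have $\dim_{y_0}Y\geq n[F:\mathbb Q]$.*

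*Proof.* Let $(R,\mathfrak m)$ be the completed local ring of $\mathfrak X$ at $\rho$. By (O), the $(-1)$-eigenspace of a complex conjugation on $\mathfrak{so}_N=\bigwedge^2\rho$ has dimension $n^2$. Obstruction theory and the global Euler characteristic formula give
$$\dim R\geq h^1(G_{F,S},\mathfrak{so}_N)-h^2(G_{F,S},\mathfrak{so}_N)=n^2[F:\mathbb Q].$$

For $v\mid p$, let $R/I_v$ be the quotient over which the triangulation of Lemma 2.1.1 deforms. By (G) and [BC, Props 2.3.6 and 2.3.9], this quotient exists and the deformed triangulation is unique. Uniqueness implies that it is self-dual.

Let $Q_v$ be the quotient of $D_{rig}(\mathfrak{so}_N|_{G_{F_v}})$ by the stabiliser of the flag. It is a successive extension of the $n(n-1)$ modules $\mathcal R(\delta_{v,i}^{-1}\delta_{v,j}^{\pm1})$ with $i<j$. By (G) we have $H^0(Q_v)=H^2(Q_v)=0$, and so $\dim H^1(Q_v)=n(n-1)$.

Along a small extension with kernel $J$, the lifts of a self-dual flag form a torsor under $Q_v\otimes J$. A $(\varphi,\Gamma)$-stable lift exists exactly when the class of this torsor in $H^1(Q_v)\otimes J$ vanishes. These classes give an injection $(I_v/\mathfrak mI_v)^*\to H^1(Q_v)$. Thus $I_v$ has at most $n(n-1)$ generators, and
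$$\dim R\Big/\sum_vI_v\geq\big(n^2-n(n-1)\big)[F:\mathbb Q]=n[F:\mathbb Q].$$
By (T1), the ring $R/\sum_v I_v$ is a quotient of $\widehat{\mathcal O}_{Y,y_0}$. ∎

**2.4.3. Proof of Proposition 2.1.3.** Choose an affinoid neighbourhood $\Omega$ of $y_0$ on which the $|\delta_{y,v,j}(p)|$ are constant and the local points lie in $U_{tri}$. Restrict to $L$, compose the parameters with the norm, and twist by $\psi$. After shrinking $\Omega$, the new parameters are regular, so we obtain points of $X$. Since $X_0$ is the only component through $x_0$, we can shrink again so that they lie in $X_0$.

By Proposition 2.3.3 and (U3), every $y\in\Omega$ now gives a point of $\mathcal E_U$. This assignment is finite-to-one. Indeed, the irreducible representation $\rho_y|_{G_L}$ determines $\rho_y$ up to a character of $\mathrm{Gal}(L/F)$, and local norm groups have finite index. By (U1), the fibres of $\kappa|_\Omega$ are finite.

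It follows that $\mathcal O_{\mathcal W,\kappa(y_0)}\to\mathcal O_{Y,y_0}$ is finite. It is injective by Lemma 2.4.2. Hence arbitrarily small affinoid neighbourhoods of $y_0$ are finite and surjective over neighbourhoods of $\kappa(y_0)$. Put
$$k^{(m)}_{v,j}=k_{v,j}+(n+1-j)(p-1)p^m.$$
For large $m$ we find points $y_m\in\Omega$ with $\kappa(y_m)=z^{k^{(m)}}$ and $y_m\to y_0$. They have bounded degree, so we may assume that they are defined over $E$.

Let $\rho_m=\rho_{y_m}$. At $v\mid p$ it is trianguline with a parameter of the form $z^k\mathrm{unr}(\varphi)$ whose weights strictly decrease. It is therefore de Rham [BC, Prop. 2.3.4]. The valuations of the $\varphi_i$ are widely separated, so it is crystalline. Thus $(\rho_m)$ is a regular approximation.

By (U1), the point of $\mathcal E_U$ attached to $y_m$ is classical for large $m$. Base change to $\mathrm{GL}_N$ shows that $(\rho_m\otimes\psi)|_{G_L}$ is automorphic. We untwist and descend to $F'=L^+$ by [BLGGT, Lemmas 2.2.1 and 2.2.2]. ∎

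### 2.5. The Orthogonal Eigenvariety

Let $K$ be totally real of even degree. In 2.5.1–2.5.3 we allow any $n\geq1$.

**2.5.1.** Let $\eta:G_K\to\{\pm1\}$ be a character with $\eta(c)=(-1)^n$ for all complex conjugations $c$. Take the sum of $n-1$ hyperbolic planes and the norm form attached to $\eta$. At each real place it has the determinant of the positive definite form, and the two Hasse invariants differ by a sign which is independent of the place.

There is an even number of real places, so there is a positive definite space $V$ with the same finite completions. Put $G=\mathrm{SO}(V)$. This group is quasi-split at all finite places.

The *weight* of an automorphic representation $\sigma$ of $G$ is the infinitesimal character of $\sigma_\infty^\vee$. It is a tuple of integers with $k_{\tau,1}>\dots>k_{\tau,n-1}>|k_{\tau,n}|$. We call such tuples *strictly dominant*. For finite $v$, let $\phi(\sigma_v)$ be the semisimple $2n$-dimensional representation of $W_{K_v}$ attached to $\sigma_v$ by Arthur.

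We need three facts. The first two follow from the multiplicity formula of [Ta2]. For the local assertions see [Mœ] and [Xu].

- **(A1)** Let $\Pi$ be a self-dual cuspidal representation of $\mathrm{GL}_{2n}(\mathbb A_K)$ with central character $\eta$ and $\mathrm{rec}(\Pi_\tau)=\bigoplus_j I(k_{\tau,j})$, where $k_{\tau,1}>\dots>k_{\tau,n}\geq0$. Then there is a $\sigma$ of weight $(k_{\tau,1},\dots,k_{\tau,n-1},\pm k_{\tau,n})$ with $\phi(\sigma_v)=\mathrm{rec}(\Pi_v)^{ss}$ for all finite $v$. We can take $\sigma_v$ spherical, for a hyperspecial subgroup independent of $\Pi$, wherever $\Pi$ is unramified. (The archimedean parameters force $\Pi$ to be orthogonal, and cuspidality makes the multiplicity condition empty.)
- **(A2)** Every $\sigma$ has a parameter $\boxplus_i\pi_i[d_i]$ with the $\pi_i$ self-dual and cuspidal. At a finite place its associated Weil group representation is $\phi(\sigma_v)$. At a real place it has infinitesimal character $\{\pm k_{\tau,j}\}$ and is a sum of distinct irreducible orthogonal representations of $W_{\mathbb R}\times\mathrm{SL}_2$.
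- **(A3)** The map $\phi$ is compatible with parabolic induction. Consequently, for $w\in W_{K_v}$ there is an element $Z_w$ of the Bernstein centre which acts on $\sigma_v$ by $\mathrm{tr}\,\phi(\sigma_v)(w)$. Since packets are finite, only finitely many Bernstein components have a given restriction of $\phi$ to inertia.

**2.5.2.** Suppose that $\eta$ is trivial at the places above $p$, so that $G$ is split there. Let $T=\prod_{v\mid p}(K_v^\times)^n$ be the diagonal torus of a Borel subgroup $B$, and put $\varrho=(n-1,\dots,1,0)$.

Fix a tame level. Let $\mathcal E$ be the eigenvariety of $G$ for the operators $Z_w$ at all $v\nmid p$ ([Em2, §2.3]; see also [Lo]). We write its points as $(\theta,\delta)$, where $\theta$ is the system of Hecke eigenvalues and $\delta z^{-\varrho}\delta_B^{1/2}$ is the character of $T$ in Emerton's Jacquet module.

A representation $\sigma$ of this tame level and of weight $k$, with $\mathrm{unr}(\varphi)$ in the normalised Jacquet module of $\sigma_p$, gives a point with $\delta=z^k\mathrm{unr}(\varphi)$. We call these points *classical*. The following properties are standard [Em1, §§4.2, 4.4].

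- **(E1)** The map from $\mathcal E$ to the space of characters of $T$ is finite.
- **(E2)** We have $|\delta(t)|\leq1$ whenever $\alpha(t)$ is integral for all positive roots $\alpha$.
- **(E3)** A point with $\delta=z^k\mathrm{unr}(\varphi)$, for any integral $k$, has a connected affinoid neighbourhood in which the classical points are Zariski dense. This remains true if we require all $k_{\tau,j}-k_{\tau,j+1}$ and $k_{\tau,n}$ at these classical points to exceed a given bound.
- **(E4)** If $k$ is strictly dominant and $(\theta,z^k\mathrm{unr}(\varphi))\in\mathcal E$ is not classical, then $(\theta,z^{s(k)}\mathrm{unr}(\varphi))\in\mathcal E$ for a simple reflection $s$ at one embedding $\tau$.

For (E4), apply $X_{-\alpha}^{\langle k,\alpha^\vee\rangle}$ to an eigenvector, for each simple root $\alpha$. If all the results vanish, the eigenvector is locally algebraic. Otherwise one of them is an eigenvector with the stated character.

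**2.5.3. Lemma.** *Let $e=(\theta,\delta)\in\mathcal E$ with $\delta=z^k\mathrm{unr}(\varphi)$.*

*(a) There is a semisimple representation $\rho_e:G_K\to\mathrm{GL}_{2n}(\overline{\mathbb Q}_p)$ with $\mathrm{tr}\,\rho_e(w)=\theta(Z_w)$ at almost all places.*

*(b) If $\bar\rho_e$ is irreducible, then for $v\mid p$ and $i<n$ there is a non-zero map*
$$\mathcal R(\delta_{v,1}\cdots\delta_{v,i})\to{\textstyle\bigwedge^i}D_{rig}(\rho_e|_{G_{K_v}}).$$

*Proof.* Take a reduced neighbourhood $\Omega$ and a dense set of classical points as in (E3). At these points every constituent $\pi_i$ in (A2) is regular algebraic up to a twist, so it has a Galois representation [BLGGT, Thm 2.1.1]. The traces interpolate to a pseudocharacter over $\Omega$ [Ch1, Prop. 7.1.1]. Specialising at $e$ proves (a).

In case (b) the pseudocharacter is residually irreducible, so it is the trace of a representation over $\mathcal O(\Omega)$. At our dense set of points the parameter is then cuspidal. By local-global compatibility, the representation at such a point is crystalline with the weights $\pm k_j$ and eigenvalues $\varphi_j^{\pm1}$ of that point.

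The largest weight of its $i$th exterior power is $k_1+\dots+k_i$. A crystalline eigenvector with eigenvalue $\varphi_1\cdots\varphi_i$ therefore gives the required map at that point. The dimension of the space of such maps is upper semicontinuous on $\Omega$ [KPX, Thm 4.4.5], so it is positive at $e$. ∎

**2.5.4. Proof of Proposition 2.1.4.** Take $\eta=\det\rho|_{G_K}$, which is also the determinant of $\rho_m|_{G_K}$ for large $m$. It has the required sign by (O), and it is trivial above $p$ by (G). We keep the notation $\delta_{v,j}$, $\delta_{v,j}^{(m)}$ for the parameters over $K$, obtained by composing with norms. We pass to subsequences without comment.

*Step 1: a common level.* By (A1), each $\rho_m|_{G_K}$ gives an automorphic representation $\sigma_m$ of $G$.

Let $v\nmid p$. The traces of $\rho_m$ on inertia at $v$ are sums of $N$ roots of unity of bounded degree over $E$. They lie in a finite set, so they are eventually independent of $m$. By (A3), all $\sigma_m$ have a common tame level. Their Hecke eigenvalues are $\theta_m(Z_w)=\mathrm{tr}\,\rho_m(w)$.

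*Step 2: the outer automorphism.* At $v\mid p$, the representation $\sigma_{m,v}$ is an irreducible principal series. Its Jacquet module contains all Weyl conjugates of the inducing character. Hence $\sigma_m$ gives a point $(\theta_m,\delta')$ of $\mathcal E$ with $\delta'_{v,j}=\delta^{(m)}_{v,j}$ for $j<n$ and
$$\delta'_{v,n}=\prod_{\tau\mid v}\tau^{\,s_\tau k^{(m)}_{v,n}}\cdot\mathrm{unr}(\varphi^{(m)}_{v,n})^{s_v}.$$
Here $s_\tau$ and $s_v$ are signs, which we may take independent of $m$.

Applying (E2) to $t=(p,\dots,p,p^{\pm1})$ shows that $\mathrm{val}_p\,\delta'_{v,n}(p)$ is bounded as $m\to\infty$. On the other hand,
$$\mathrm{val}_p\,\delta'_{v,n}(p)-s_v\,\mathrm{val}_p\,\delta^{(m)}_{v,n}(p)=k^{(m)}_{v,n}\sum_{\tau\mid v}(s_\tau-s_v).$$
The non-zero terms of the sum have the same sign, and $k^{(m)}_{v,n}\to\infty$. So $s_\tau=s_v$ for all $\tau\mid v$.

By (E1) our points now converge to a point $e=(\theta,\delta')$ with
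$$\theta(Z_w)=\mathrm{tr}\,\rho(w),\qquad\delta'_v=(\delta_{v,1},\dots,\delta_{v,n-1},\delta_{v,n}^{s_v}).$$
Its weight is strictly dominant by (R), even where $k_{\tau,n}=0$.

*Step 3: classicality.* Suppose that $e$ is not classical. By (E4) there is another point $(\theta,\delta'')$, whose weight is obtained by subtracting $c\alpha$ at some $\tau\mid v$. Here $\alpha$ is a simple root and $c>0$.

The simple roots are $e_i-e_{i+1}$ and $e_{n-1}+e_n$. In every case there is an $i<n$ such that the first $i$ coordinates of $\alpha$ have sum $1$. For this $i$ we have
$$\delta''_{v,1}\cdots\delta''_{v,i}=\tau^{-c}\,\delta_{v,1}\cdots\delta_{v,i}.$$
By Lemma 2.5.3(b), the rank one module of this character has a non-zero map to $\bigwedge^iD_{rig}(\rho|_{G_{K_v}})$.

By Lemma 2.1.1, the target is a successive extension of modules $\mathcal R(\delta_J)$, where $\delta_J$ is a product of $i$ different members of $\{\delta_{v,j}^{\pm1}\}$. Thus
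$$\tau^{-c}\,\delta_{v,1}\cdots\delta_{v,i}=z^a\delta_J$$
for some $J$ and some $a\geq0$. Comparing unramified parts and using (G) gives $\delta_J=\delta_{v,1}\cdots\delta_{v,i}$. Then $a_\tau=-c<0$, a contradiction.

So $e$ comes from an automorphic representation $\sigma$. We have $\phi(\sigma_v)=WD(\rho|_{G_{K_v}})^{ss}$ at every finite place. Away from $p$ this is read off from $\theta$, and above $p$ from $\delta'$.

*Step 4: cuspidality.* Let $\boxplus_i\pi_i[d_i]$ be the parameter of $\sigma$. We claim that each summand has a Galois representation. This is known if $\pi_i$ has distinct weights at every real place.

Otherwise (A2) forces $d_i=1$, and at some real place $\pi_i$ contains $1\oplus\mathrm{sgn}$. Its rank is then even, so (A2) also shows that all its archimedean parameters have the shape required in (A1). By (G), above $p$ it is unramified with trivial central character. Hence $\pi_i$ descends to a definite even orthogonal group which is split above $p$. Lemma 2.5.3(a), applied to that group, proves the claim.

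The sum of these Galois representations is $\rho|_{G_K}$, which is irreducible. So the parameter is a single cuspidal representation $\Pi$. By (A2) it has the local components required in 1.1.1. ∎

## 3. Applications to Motives

### 3.1. The Potential Automorphy Theorem

**3.1.1. Proof of Theorem 1.1.2.** Take $F'$ and $(\rho_m)$ from Proposition 2.1.3, and let $F'/K$ be soluble. Call a totally real multiquadratic extension $K'\neq K$ of $K$ *good* if it is linearly disjoint from the field cut out by $\bar\rho|_{G_K}$. By soluble descent and base change, every $\rho_m$ is automorphic over a good field. By Proposition 2.1.4, the representation $\rho|_{G_{K'}}$ corresponds to a cuspidal representation $\Pi_{K'}$.

We descend to $K$ by a patching argument of Blasius–Ramakrishnan type, using cyclic base change [ArC]. Choose quadratic extensions $K_1,K_2$, with characters $\omega_1,\omega_2$, such that $K_1K_2$ is good of degree $4$. Each $\Pi_{K_i}$ is Galois invariant, so it is the base change of a cuspidal $\pi_i$. The two $\pi_i$ have the same cuspidal base change to $K_1K_2$. After twisting each $\pi_i$ by a power of $\omega_i$, we may therefore assume $\pi_1=\pi_2=\Pi$.

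Let $K_3$ be a third quadratic extension with $K_1K_2K_3$ good of degree $8$. The base change of $\Pi$ to $K_3$ is a twist of $\Pi_{K_3}$ by a power of $\omega_1$, and also by a power of $\omega_2$. Since $\rho$ stays irreducible over $K_1K_2K_3$, we have $\Pi_{K_3}\not\cong\Pi_{K_3}\otimes\omega_1\omega_2$. So this base change equals $\Pi_{K_3}$. Any given place of $K$ splits in some such $K_3$. Hence $\Pi$ has the required local component at every place, and $\rho|_{G_K}$ is automorphic.

For the last assertion, Brauer's theorem gives $1=\sum_i n_i\,\mathrm{Ind}_{K_i}^F\xi_i$ on $\mathrm{Gal}(F'/F)$, where the $F'/K_i$ are soluble and the $\xi_i$ are characters. Let $\Pi_i$ correspond to $\rho|_{G_{K_i}}$. For a large finite set of places $\Sigma$ we get
$$L^\Sigma(s,\rho)=\prod_iL^\Sigma(s,\Pi_i\otimes\xi_i)^{n_i},$$
which is meromorphic. Local $\gamma$-factors depend only on the semisimplified parameter. They are inductive up to Langlands' constants, whose global product is $1$. So the functional equations of the $\Pi_i\otimes\xi_i$ combine to give that of $\Lambda(s,\rho)$. ∎

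### 3.2. Compatible Systems

Let $G_\ell$ be the Zariski closure of $\rho_\ell(G_F)$. Throughout this subsection we assume (R), (O), and $G_{\ell_0}\supset\mathrm{SO}_{2n}$ for some prime $\ell_0$.

**3.2.1. Lemma.** *For every $p$, the group $G_p^\circ$ is geometrically a product $\prod_i\mathrm{SO}(V_i)$ for an orthogonal decomposition into spaces of even dimension at least $4$. For a set of primes $p$ of density one, each irreducible summand of $\rho_p\otimes\overline{\mathbb Q}_p$ is residually irreducible on $G_{F(\zeta_p)}$.*

*Proof.* The semisimple rank of $G_p^\circ$ is independent of $p$ [Hui, Thm 3.19], so it equals $n$. The root subsystems of $D_n$ of rank $n$ are products of systems $D_a$ with $a\geq2$. This gives the first claim.

By a theorem of Serre, the field $F^{conn}$ cut out by $G_p/G_p^\circ$ is independent of $p$. By [La, Thm 3.17], for a set of $p$ of density one, the commutator subgroup of $\rho_p(G_{F^{conn}})$ contains the image of a hyperspecial subgroup of the simply connected cover of $G_p^\circ$. The reductions of the $V_i$ are irreducible and pairwise non-isomorphic for this subgroup. If $p$ is unramified in $F^{conn}$, then $G_{F(\zeta_p)}$ and $G_F$ have the same orbits on the $V_i$. The second claim follows. ∎

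**3.2.2. Lemma.** *If $F=\mathbb Q$, then $G_p\supset\mathrm{SO}_{2n}$ for a set of primes $p$ of density one.*

*Proof.* Take a large $p$ from Lemma 3.2.1 and suppose that there are at least two $V_i$.

If $\rho_p\otimes\overline{\mathbb Q}_p$ were irreducible, it would be induced. Its trace would then vanish on a set of Frobenius elements of positive density. This is impossible, because the trace does not vanish identically on any component of $G_{\ell_0}$.

So there are at least two irreducible summands. Each is orthogonal of even dimension and has an even number of zero weights. One of them therefore has distinct weights. By [BLGGT, Thm C] it becomes automorphic over some number field. Let $\rho'$ be the $\ell_0$-adic representation of the resulting automorphic representation.

The Frobenius polynomials of $\rho'$ divide those of $\rho_{\ell_0}$. The same divisibility holds on the connected monodromy group of $\rho_{\ell_0}\oplus\rho'$. The kernel of the projection from this reductive group to $\mathrm{SO}_{2n}$ is thus unipotent, hence trivial. We obtain a representation of $\mathrm{SO}_{2n}$ whose weights form a non-empty proper subset of the standard weights. But the Weyl group permutes the standard weights transitively, a contradiction. ∎

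**3.2.3. Proof of Theorem 1.2.2.** Consider the primes $p$ which split completely in the extension of $F$ cut out by $\det\rho_{\ell_0}$. They have positive density. If $p$ is large, then $\rho_p$ is crystalline with weights in the Fontaine–Laffaille range. By the two lemmas, $\bar\rho_p|_{G_{F(\zeta_p)}}$ is absolutely irreducible outside a set of density zero.

It remains to check (G). For $v\mid p$, the roots of $P_v$ have the form $\varphi_j^{\pm1}$, since the determinant is $1$. If $p^b\prod\varphi_j^{a_j}$ is a root of unity, then $b=0$ by taking absolute values. This root of unity has degree at most $(2n)!$ over $\mathbb Q$.

There are thus finitely many relations to exclude. They define a proper closed conjugation-invariant subvariety of $\mathrm{SO}_{2n}$. By Serre's form of the Chebotarev theorem, $\rho_{\ell_0}(\mathrm{Frob}_v)$ lies in it only for a set of $v$ of density zero. ∎

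### 3.3. The Weighted Dwork Family

**3.3.1.** We compute the Hodge numbers on the Fermat fibre and the monodromy from the hypergeometric exponents, following Katz [Ka]. See [AC, §2] for this method applied to summands with several Jordan blocks at infinity. The family $X_t$ is smooth over $\mathbb Z[1/2d,t,1/(t^d-1)]$, so for rational $t\neq1$ the semisimplified realisations of $M_t$ form an orthogonal compatible system.

**3.3.2. Proof of Theorem 1.2.4.** We check the hypotheses of Theorem 1.2.2.

*Property (R).* The group $\mu_d^{2n}$ acts on $X_0$. The fibre $M_0$ is the sum of the eigenlines for the characters $j\cdot(1,\dots,1,2)$ with $1\leq j\leq 2n$ [Ka, §3]. Before the Tate twist, the $j$th line has Hodge degree
$$\frac{(2n-1)j+(2j\bmod d)}{d}-1=\begin{cases}j-1&j\leq n,\\ j-2&j>n.\end{cases}$$
Hodge numbers are constant in the family. So the weights of $M_t$ are $\pm(n-1),\dots,\pm1,0,0$.

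*Property (O).* Complex conjugation on $X_0(\mathbb C)$ exchanges the lines $j$ and $d-j$. Since $d$ is odd, its trace is $0$. The trace is locally constant on $\mathbb R\setminus\{1\}$, so it vanishes for all $t<1$.

*Monodromy.* By [Ka, Thm 5.3], away from $t=0$ the local system of the $M_t$ is the pullback under $t\mapsto t^d$ of an irreducible hypergeometric local system. Its exponents are $1/d,\dots,2n/d$ at zero and $0,\dots,0,1/2$ at infinity. The hypergeometric group therefore contains a reflection of determinant $-1$ and a unipotent element with Jordan blocks of sizes $2n-1$ and $1$.

By Clifford theory, the identity component of its Zariski closure acts through irreducible summands of equal dimension. One of them has dimension at least $2n-1$, so there is only one. An irreducible connected subgroup of $\mathrm{SL}_{2n}$ which is normalised by such a reflection is $\mathrm{SL}_{2n}$ or $\mathrm{SO}_{2n}$ [BH, Prop. 6.4]. Ours preserves the intersection form, so it is $\mathrm{SO}_{2n}$.

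Fix $\ell_0$. Since the geometric monodromy group is semisimple, the open image theorem of Cadoret–Tamagawa [CT, Thm 1.1] applies. It shows that $G_{\ell_0}\supset\mathrm{SO}_{2n}$ for all but finitely many $t\in\mathbb Q$. Theorem 1.2.2 now completes the proof. ∎

## References

[AC] L. A'Campo, *Dwork motives, monodromy and potential automorphy*, arXiv preprint, 2024.

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-parameters of classical groups*, arXiv preprint, 2024.

[Ar] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61, 2013.

[ArC] J. Arthur, L. Clozel, *Simple algebras, base change, and the advanced theory of the trace formula*, Ann. of Math. Stud. 120, 1989.

[BC] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).

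[BCGP1] G. Boxer, F. Calegari, T. Gee, V. Pilloni, *Abelian surfaces over totally real fields are potentially modular*, Publ. Math. IHÉS 134 (2021).

[BCGP2] G. Boxer, F. Calegari, T. Gee, V. Pilloni, *Modularity theorems for abelian surfaces*, arXiv preprint, 2025.

[BH] F. Beukers, G. Heckman, *Monodromy for the hypergeometric function ${}_nF_{n-1}$*, Invent. Math. 95 (1989).

[BHS1] C. Breuil, E. Hellmann, B. Schraen, *Une interprétation modulaire de la variété trianguline*, Math. Ann. 367 (2017).

[BHS2] C. Breuil, E. Hellmann, B. Schraen, *Smoothness and classicality on eigenvarieties*, Invent. Math. 209 (2017).

[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).

[Ch1] G. Chenevier, *Familles p-adiques de formes automorphes pour $\mathrm{GL}_n$*, J. Reine Angew. Math. 570 (2004).

[Ch2] G. Chenevier, *On the infinite fern of Galois representations of unitary type*, Ann. Sci. ÉNS 44 (2011).

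[CT] A. Cadoret, A. Tamagawa, *A uniform open image theorem for ℓ-adic representations, I*, Duke Math. J. 161 (2012).

[Em1] M. Emerton, *Jacquet modules of locally analytic representations of p-adic reductive groups, I*, Ann. Sci. ÉNS 39 (2006).

[Em2] M. Emerton, *On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms*, Invent. Math. 164 (2006).

[FKP] N. Fakhruddin, C. Khare, S. Patrikis, *Lifting G-irreducible but $\mathrm{GL}_n$-reducible Galois representations*, arXiv:1908.07929.

[HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.

[HMS] E. Hellmann, C. Margerin, B. Schraen, *Density of automorphic points in deformation rings of polarized global Galois representations*, Duke Math. J. 171 (2022).

[HSBT] M. Harris, N. Shepherd-Barron, R. Taylor, *A family of Calabi–Yau varieties and potential automorphy*, Ann. of Math. 171 (2010).

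[Hui] C. Y. Hui, *Monodromy of Galois representations and equal-rank subalgebra equivalence*, Math. Res. Lett. 20 (2013).

[Ka] N. Katz, *Another look at the Dwork family*, in Algebra, Arithmetic, and Geometry II, Birkhäuser, 2009.

[KPX] K. Kedlaya, J. Pottharst, L. Xiao, *Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules*, J. Amer. Math. Soc. 27 (2014).

[KS] A. Kret, S. W. Shin, *Galois representations for even general special orthogonal groups*, arXiv:2010.08408.

[La] M. Larsen, *Maximality of Galois actions for compatible systems*, Duke Math. J. 80 (1995).

[Lo] D. Loeffler, *Overconvergent algebraic automorphic forms*, Proc. London Math. Soc. 102 (2011).

[Mœ] C. Mœglin, *Paquets stables des séries discrètes accessibles par endoscopie tordue; leur paramètre de Langlands*, Contemp. Math. 614 (2014).

[NT] J. Newton, J. Thorne, *Symmetric power functoriality for holomorphic modular forms*, Publ. Math. IHÉS 134 (2021).

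[PT] S. Patrikis, S. Tang, *Potential automorphy of $\mathrm{GSpin}_{2n+1}$-valued Galois representations*, arXiv:1910.03164.

[PW] H. Peng, D. Whitmore, *An R=T theorem for certain orthogonal Shimura varieties*, arXiv:2602.04778.

[Q] L. Qian, *Potential automorphy for $\mathrm{GL}_n$*, Invent. Math. 231 (2023).

[Ta1] O. Taïbi, *Eigenvarieties for classical groups and complex conjugations in Galois representations*, Math. Res. Lett. 23 (2016).

[Ta2] O. Taïbi, *Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups*, J. Eur. Math. Soc. 21 (2019).

[Wu] Z. Wu, *Local models for the trianguline variety and partially classical families*, arXiv:2103.03823.

[Xu] B. Xu, *On Mœglin's parametrization of Arthur packets for p-adic quasisplit Sp(N) and SO(N)*, Canad. J. Math. 69 (2017).
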